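\documentclass[aps,pra,twocolumn,floatfix]{revtex4}
\usepackage{amsmath,amssymb,bm}
\newcommand{\ua}{\uparrow}
\newcommand{\da}{\downarrow}
\newcommand{\Scal}{{\cal S}}
\newcommand{\Xcal}{{\cal X}}
\newcommand{\Vh}{\hat V}
\newcommand{\Jv}{\bm{J}}
\newcommand{\sv}{\bm{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\mathrm{Re}}

\begin{document}

\title{Uniform Gap of the Spin-Singlet Quantum Hall State
in Two-Component Bose Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a two-component Bose gas with repulsive contact interactions
in the lowest Landau level has an energy gap above its zero-energy states
in the thermodynamic limit. Every nonzero eigenvalue is at least $1/12$ of
the smallest two-body pseudopotential. The bound holds for all particle
numbers and all positive intracomponent and intercomponent couplings, on
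the plane and on sufficiently large tori. The Halperin $(221)$ state at
$\nu=1/3+1/3$ therefore has finite neutral and charge gaps, as exact
diagonalization of small systems had indicated. The interaction is not
truncated, and all constants in the proof follow from closed formulas.
\end{abstract}
\maketitle

% [ Introduction ]

Bosonic atoms in the lowest Landau level (LLL) of a rotating trap interact
through a single Haldane pseudopotential, for which the Laughlin state is
an exact ground state \cite{Cooper08,Wilkin98,Haldane83}. Whether such
Hamiltonians stay gapped in the thermodynamic limit was open for four
decades. A gap has now been proved for the fermionic Laughlin state at the
filling factor $\nu=1/3$ \cite{OpenAI26,Scheer26,Gao26}. For scalar
bosons, Seidel and Tang \cite{Seidel26} have reported a proof at $\nu=1/2$
that can be checked by hand, and have given a computer-assisted proof for
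the three-body parent Hamiltonian of the Moore-Read state
\cite{Comment_Shen}.

Two-component gases have so far been studied numerically. Furukawa and
Ueda \cite{Furukawa12} found signatures of gapped spin-singlet states at
$\nu=k/3+k/3$ (see also Ref.~\cite{Grass12}). For $k=1$ the ground state is
the Halperin $(221)$ state \cite{Halperin83,Paredes02}, and they observed a
stable gap for up to ten particles. For $k=2$ they proposed a non-Abelian
spin-singlet state \cite{Ardonne99}, with which a composite fermion state
was later found to compete \cite{Wu13,Furukawa17}. To our knowledge, none
of these gaps has been shown to survive in the thermodynamic limit. The
scalar theorems cover only symmetric orbital wave functions, and they
cannot extend to arbitrary permutation symmetry: for spin-$1/2$ fermions,
the same interaction gives a ferromagnet with gapless spin waves.

% [ This paper ]

In this paper, we establish the gap for $k=1$ at every ratio of the
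repulsive couplings. We use the spectator formalism of
Ref.~\cite{Seidel26} and two of its tools, namely counting particles in a
coherent orbital and symmetrizing one member of a pair with the other
particles. We add three ingredients. The pair is also split in a way that
partly reverses the spin, which exploits the restriction to two
components. A contact component is subtracted before the symmetrization,
which strengthens the resulting inequality. The terms of higher order
generated by this subtraction are controlled by Bose symmetry and by the
eigenvalue equation.

% [ System setting and result ]

We consider $N=N_\ua+N_\da$ bosons in the LLL with the magnetic length
$\ell$ and the Hamiltonian
\begin{equation}\label{eq:Hint}
 H_\mathrm{int}=\sum_{\alpha=\ua,\da}g_\alpha\sum_{i<j}
 \delta(z_i^\alpha-z_j^\alpha)
 +g_{\ua\da}\sum_{i,j}\delta(z_i^\ua-z_j^\da),
\end{equation}
where all three couplings are positive. On the plane, its zero-energy
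states are the multiples of
\begin{equation}
 \tilde\Psi^{221}=\prod_{i<j}(z_i^\ua-z_j^\ua)^2
 \prod_{i<j}(z_i^\da-z_j^\da)^2\prod_{i,j}(z_i^\ua-z_j^\da).
\end{equation}
Our result is that, {\it for all $N_\ua$ and $N_\da$, every nonzero
eigenvalue $E_\mathrm{int}$ of $H_\mathrm{int}$ satisfies}
\begin{equation}\label{eq:main}
 E_\mathrm{int}\ge\frac{V_0}{12},\qquad
 V_0\equiv\frac{\min(g_\ua,g_\da,g_{\ua\da})}{4\pi\ell^2}.
\end{equation}
{\it This holds on the plane, and on all sufficiently large rectangular
tori whose aspect ratio lies in a fixed compact subset of $(0,\infty)$.}
Since $V_0$ is a two-particle eigenvalue on the plane, the bound is optimal
within a factor of $12$ for all couplings. For equal couplings $g$ it gives
$0.0066g/\ell^2$, while the numerical gap is about $0.035g/\ell^2$
\cite{Furukawa12}.

% [ Charge gap ]

Equation~\eqref{eq:main} also bounds the charge gap used in
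Ref.~\cite{Furukawa12},
\begin{equation}
\begin{split}
 \Delta(N)={}&E_0(\tfrac N2+1,\tfrac N2)+E_0(\tfrac N2-1,\tfrac N2)\\
 &-2E_0(\tfrac N2,\tfrac N2),
\end{split}
\end{equation}
where $E_0(N_\ua,N_\da)$ is the ground-state energy. On a torus with
$N_V=3N/2$ flux quanta, the three $(221)$ states \cite{KeskiVakkuri93} have
zero energy, and so does any state obtained from them by removing
particles. Suppose that a zero-energy state existed with one more $\ua$
particle. As a function of one $\ua$ coordinate, it would have
$2(N/2)+N/2=N_V$ zeros at the other particles, and hence no further zeros.
This is impossible, because the boundary conditions fix the sum of the
zeros modulo the periods. Thus $\Delta(N)\ge V_0/12$ at $\nu=1/3+1/3$ on
large tori, whereas $\Delta$ vanishes for every smaller even particle
number on the same torus.

% [ Tagged pair ]

We first prove Eq.~\eqref{eq:main} on the plane. We rescale the coordinates
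so that wave functions are holomorphic with the measure
$e^{-|z|^2}d^2z/\pi$, and treat the components as a spin $\sv_i$ of
magnitude $1/2$. Let $P_{ij}$ project onto zero relative angular momentum;
it replaces $z_i$ and $z_j$ by their mean. Let $T_{ij}$ exchange both
coordinates and spins. The operator $H=\sum_{i<j}P_{ij}$ has the same
kernel as $H_\mathrm{int}$, and $H_\mathrm{int}\ge V_0H$. Sectors of fixed
degree are finite dimensional, so it suffices to show that $H\Psi=E\Psi$
with $E>0$ implies $E\ge1/12$.

We normalize $\Phi=P_{12}\Psi$ to unity. In this state the pair $(1,2)$
behaves as one particle of charge $2$ with a spin $\Jv$ of magnitude $1$.
From now on $i,j,l\ge3$ label the other particles, called spectators. We
set $\Vh=\sum_{i<j}P_{ij}$, and a subscript in parentheses lists spectators
omitted from a sum. Using $P_{1i}\Psi=T_{2i}\Phi$, we obtain
\begin{equation}\label{eq:eigen}
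 \Big(1+\sum_iw_i+\Vh\Big)\Phi=E\Phi,
\end{equation}
with $w_i=P_{12}(T_{1i}+T_{2i})P_{12}$. We use the orthonormal relative
coordinates
\begin{equation}
\begin{gathered}
 x=\frac{z_1-z_2}{\sqrt2},\qquad b=\frac{2z_3-z_1-z_2}{\sqrt6},\\
 d=\frac{3z_4-z_1-z_2-z_3}{\sqrt{12}}.
\end{gathered}
\end{equation}
We say that spectator $3$ is in the channel $c=m_+$ or $m_-$ if the degree
in $b$ is $m$ and $\Jv+\sv_3$ has magnitude $3/2$ or $1/2$, respectively.
Channels of the other spectators are defined likewise. Since $P_{12}T_{13}$
sends $b$ to $-b/2$, the operator $w_i$ is diagonal, with
\begin{equation}
 w(m_+)=2(-\tfrac12)^m,\qquad w(m_-)=-(-\tfrac12)^m .
\end{equation}
The channels $0_-$ and $1_+$ are absent from $\Phi$, because a
translation-invariant polynomial of three coordinates is always symmetric
in degree $0$ and never symmetric in degree $1$.

For a function $f$ of the channel, we write
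\begin{equation}
 \la f\ra=\sum_i\la\Phi,f_i\Phi\ra,\quad
 U[f]=\sum_i\la\Phi,f_i\Vh_{(i)}\Phi\ra .
\end{equation}
We also set $V=\la\Phi,\Vh\Phi\ra$ and
$V_2=\sum_{i<j}\la\Phi,P_{ij}\Vh_{(ij)}\Phi\ra$. Then
\begin{equation}\label{eq:E}
 E=1+\la w\ra+V .
\end{equation}
The most negative allowed value of $w$ is $-1/4$, attained in the channels
$3_+$ and $2_-$. We denote by $Q_i$ the projector onto these two channels.

% [ Counting inequality ]

We need two auxiliary bounds. The first is a form of the counting
inequality of Ref.~\cite{Seidel26}. Consider the center of mass of a
cluster of $q$ particles, and let $m_j$ be the angular momentum of an
outside particle $j$ relative to it. For summable $\beta_p\ge0$, we claim
\begin{gather}
 \sum_jB(m_j)\le\sum_p\beta_p+\frac q2\big(\max_p\beta_p\big)\Vh',
 \label{eq:count}\\
 B(m)=\sum_p\beta_p\binom pm\frac{q^{p-m+1}}{(q+1)^{p+1}},\notag
\end{gather}
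where $\Vh'$ is the sum of $P_{jl}$ over the outside pairs. To prove this,
let $\hat n_\xi$ count the outside particles of either spin in the coherent
orbital centered at $\xi$. We have $\hat n_\xi\le1+\binom{\hat n_\xi}2$ and
$\int\binom{\hat n_\xi}2d^2\xi/\pi=\Vh'/2$. Let $\rho_\xi$ be the operator
$\sum_p\beta_p|p\ra\la p|$ on the center-of-mass oscillator of the cluster,
translated to $\xi$. It obeys $\rho_\xi\le\max\beta_p$ and
$q\int\rho_\xi d^2\xi/\pi=\sum\beta_p$. We multiply the inequality for
$\hat n_\xi$ by $q\rho_\xi$ and integrate. On the left, the integral is
$q/(q+1)$ times the partial trace over the joint center of mass of the
cluster and particle $j$. Each of the $p$ quanta enters their relative
motion with probability $1/(q+1)$, which gives $B$.

In particular, let
\begin{equation}
 \varphi(m)=(m+1)(3/5)^m .
\end{equation}
Taking $\beta_p\propto(p+1)(9/11)^p$ for $q=2$ and
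$\beta_p\propto(p+1)(6/7)^p$ for $q=3$, we find
\begin{equation}\label{eq:phi}
 \sum_j\varphi(m_j)\le\frac{25(q+1)}{4q}+0.71\,\Vh'\quad(q=2,3).
\end{equation}

% [ Bound from the eigenvalue equation ]

The second bound is
\begin{equation}\label{eq:V2}
 V_2\le(2+E)V+\tfrac12\la w^2\ra .
\end{equation}
On states symmetric in the spectators, $\Scal=1+\sum_iT_{1i}$ is $N-1$
times the symmetrizer of particle $1$ and the spectators. Hence it is
nonnegative. This symmetrizer commutes with $\Vh+\sum_iP_{1i}\ge0$, so that
\begin{equation*}
 0\le\Big\la\Phi,\Big(\Vh+\sum_iP_{1i}\Big)\Scal\Phi\Big\ra
 =C_0+2\,\re\,C_1+\tfrac12\la w^2\ra .
\end{equation*}
Here $C_0=\sum_{i<j}\la P_{ij}\Phi,\Scal_{(ij)}P_{ij}\Phi\ra\ge0$ and
$C_1=\sum_{i\ne j}\la\Phi,P_{ij}T_{1j}\Phi\ra$. The last term comes from
$P_{12}P_{1i}(1+T_{1i})P_{12}=w_i^2/2$. It follows that
\begin{equation*}
 \re\Big\la\Vh\Phi,\Big(2+\sum_iw_i\Big)\Phi\Big\ra
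 =2\,\re(C_0+C_1)\ge-\tfrac12\la w^2\ra .
\end{equation*}
The positivity of the symmetrizers also gives
\begin{equation*}
\begin{split}
 \|\Vh\Phi\|^2&=V+V_2+\sum_{i<j}\sum_{l\ne i,j}
 \la P_{ij}\Phi,(T_{il}+T_{jl})P_{ij}\Phi\ra\\
 &\ge V_2-V .
\end{split}
\end{equation*}
Inserting the last two inequalities in the inner product of
Eq.~\eqref{eq:eigen} with $\Vh\Phi$ yields Eq.~\eqref{eq:V2}.

% [ Central inequality ]

We now derive the central inequality. We split the pair by an isometry
$I_{r,a}$, which multiplies the wave function by $x^r/\sqrt{r!}$ and
represents $\Jv$ as the sum of $\sv_1$ and a second spin. The second spin
has magnitude $1/2$ or $3/2$. The latter choice is allowed because particle
$2$ will not be exchanged again. By the projection theorem,
$I_{r,a}^\dagger\sv_1I_{r,a}=a\Jv$ with $a=1/2$ or $a=-1/4$, respectively.
We define
\begin{equation}
 Y=I_{r,a}\Phi,\qquad Z_i=P^+_{1i}I_{r,a}Q_i\Phi,
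\end{equation}
where $P^+_{1i}=P_{1i}(\frac34+\sv_1\cdot\sv_i)$. These states obey
$T_{1i}Z_i=Z_i$, $T_{ij}Z_i=Z_j$, and $\la Y,Z_i\ra=\|Z_i\|^2$. In
particular, $\la Z_j,Z_i\ra=\la Z_i,T_{1j}Z_i\ra$ for $j\neq i$. The
expectation value of $\Scal$ in $Y-\frac12\sum_iZ_i$ is therefore
\begin{align}
 0\le{}&\la Y,\Scal Y\ra-\frac32\sum_i\|Z_i\|^2
 -\re\sum_{i\ne j}\la Y,T_{1j}Z_i\ra\notag\\
 &+\sum_{i\ne j}\la Z_i,T_{1j}Z_i\ra
 +\frac14\sum_{i,j,l}\la Z_i,T_{ij}T_{1l}Z_i\ra,\label{eq:square}
\end{align}
where $i,j,l$ are distinct in the last sum. The second term is the gain
from the subtraction.

The permutation $T_{ij}T_{1l}$ maps the pair $(1,i)$ to $(l,j)$, so each
summand of the last term is at most $\|P_{jl}Z_i\|^2$. In the third term,
$T_{1j}Z_i$ lies in the range of $P_{ij}$, so $Y$ may be replaced by
$I_{r,a}P_{ij}\Phi$. We sum Eq.~\eqref{eq:square} over $r\ge1$ with the
nonnegative weights
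\begin{equation}
\begin{aligned}
 \lambda_r&=\frac{(r-1)(r-7)(r-8)}{28\cdot2^r}&&(a=\tfrac12),\\
 \mu_r&=\frac{r(r-5)(r-6)}{60\cdot2^r}&&(a=-\tfrac14),
\end{aligned}
\end{equation}
whose total is $4/7+1/3=19/21$. Writing $\overline O$ for the weighted sum
of $I_{r,a}^\dagger OI_{r,a}$, we introduce
\begin{equation}
\begin{aligned}
 h&=\overline{T_{13}},&G&=\overline{P^+_{13}}\,Q_3,\\
 A&=\Pi\,\overline{T_{14}P^+_{13}}\,Q_3,\quad&
 K&=Q_3\overline{P^+_{13}T_{14}P^+_{13}}\,Q_3 .
\end{aligned}
\end{equation}
Here $\Pi$ symmetrizes the two pairs $(1,2)$ and $(3,4)$, and leaves
$P_{34}\Phi$ invariant. Both $h$ and $G$ are functions of the channel. With
$|\la P_{34}\Phi,A\Phi\ra|\le\frac14\|P_{34}\Phi\|^2+\|A\Phi\|^2$, we
arrive at
\begin{equation}\label{eq:master}
 0\le\frac{19}{21}+\la h-\tfrac32G\ra+\frac V2+\frac{U[G]}2
 +\sum_{i\ne j}\la\Phi,F_{ij}\Phi\ra,
\end{equation}
where $F_{34}=F\equiv K+A^\dagger A$.

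% [ Matrix elements ]

To evaluate these operators, we note that a linear substitution $\Gamma(M)$
of the coordinates satisfies the Gaussian identity
\begin{equation*}
 \sum_rs^r\la r|\Gamma(M)|r\ra=\frac1{1-sM_{xx}}\,
 \Gamma\Big(M'+\frac{sM_{\cdot x}M_{x\cdot}}{1-sM_{xx}}\Big).
\end{equation*}
Here $|r\ra=x^r/\sqrt{r!}$, and $M'$ is the block of $M$ without $x$. For a
sequence $X_r$, let
$\Xcal(y)=\sum_r(\frac{1+y}2)^rX_r=\sum_t\Xcal_ty^t$. Expanding the cubic
polynomials in the weights in terms of $\binom rt$, we get
\begin{equation}\label{eq:sums}
\begin{split}
 \sum_r\lambda_rX_r&=2\Xcal(-1)-2\Xcal_0+2\Xcal_1
 -\tfrac{13}{14}\Xcal_2+\tfrac3{14}\Xcal_3,\\
 \sum_r\mu_rX_r&=\tfrac13\Xcal_1-\tfrac4{15}\Xcal_2+\tfrac1{10}\Xcal_3 .
\end{split}
\end{equation}
In the $(x,b)$ plane, $T_{13}$ is the reflection fixing
$\tilde b=-(\sqrt3x+b)/2$, and $P_{13}$ is the projection onto $\tilde b$.
On $(\tilde b,d)$, the operator $P_{13}T_{14}$ acts by
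\begin{equation}\label{eq:Mt}
 \tilde M=\begin{pmatrix}5/6&-\sqrt2/3\\-\sqrt2/3&-1/3\end{pmatrix}.
\end{equation}
The exchange $T_{14}$ itself sends $\tilde b$ to $-(\sqrt2\zeta+x)/\sqrt3$
and $d$ to $(\sqrt2x-\zeta)/\sqrt3$, where $\zeta=(z_3+z_4-z_1-z_2)/2$.

The operators $A$ and $K$ conserve the relative angular momentum $L$ and
the total spin $S$ of the four particles. We use the orbital states
$b^md^n/\sqrt{m!n!}$ with $m+n=L$, and $\zeta^L/\sqrt{L!}$ in the range of
$A$. The orbital generating functions $\Xcal(y)$ are then
\begin{align}
 h:&\quad\frac{4(2y)^m}{(3-y)^{m+1}},\qquad
 G:\quad\frac{2^{m+3}}{(5-3y)^{m+1}},\notag\\
 A:&\quad\sqrt{\binom Lm\frac{2^m}{3^L}}\;
 \frac{2^{m+2}(3y-1)^n}{(3-y)^{L+1}},\label{eq:gen}\\
 K:&\quad\frac{16}{3^L(11-5y)^{L+1}}\,
 \Gamma\begin{pmatrix}10&8\sqrt2\\8\sqrt2&9y-7\end{pmatrix},\notag
\end{align}
where the last substitution acts on $(b,d)$.

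Each of the two sums in Eq.~\eqref{eq:sums} is multiplied by a spin factor
with the corresponding $a$. For $h$ and $G$ these factors are
$\frac12+2a\Jv\cdot\sv_3$ and $\frac34+a\Jv\cdot\sv_3$, where
$\Jv\cdot\sv_3=1/2$ in $m_+$ and $-1$ in $m_-$. For $A$ and $K$ they are
\begin{gather*}
 (\tfrac34+\sv_3\cdot\sv_4)(\tfrac12+2a\Jv\cdot\sv_4),\\
 \tfrac38+\tfrac a2\Jv\cdot\sv_3+a\Jv\cdot\sv_4+\sv_3\cdot\sv_4,
\end{gather*}
respectively, as listed in Table~\ref{tab:spin}. Because of $\Pi$, the
operator $A$ vanishes for odd $L+S$. The generating function of $h$ is of
order $y^m$, and hence
\begin{equation}\label{eq:tail}
 h(m_\pm)=w(m_\pm)\qquad(m\ge4).
\end{equation}
This cancellation is the reason for choosing cubic polynomials in the
weights.

\begin{table}
\caption{Spin factors. The signs $\pm$ refer to the channel of spectator
$3$. For $S=S_z=1$ we use
$|+\ra=(3|4\ra-|1\ra-|2\ra-|3\ra)/\sqrt{12}$ and
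$|-\ra=(2|3\ra-|1\ra-|2\ra)/\sqrt6$, where the number in a ket labels the
particle with spin $\da$.}
\label{tab:spin}
\begin{ruledtabular}
\begin{tabular}{lcc}
 & $A$ & $K$\\ \hline
$S=2$, $+$ & $1/2+a$ & $5/8+3a/4$\\
$S=0$, $-$ & $1/2-2a$ & $5/8-3a/2$\\
$S=1$, $+$ & $(1/2-3a)/\sqrt3$ & $-1/24-7a/12$\\
$S=1$, $-$ & $1/\sqrt6$ & $7/24-a/6$\\
$S=1$, off-diagonal & & $\sqrt2(1-a)/3$
\end{tabular}
\end{ruledtabular}
\end{table}

% [ Four-body term ]

We next bound the four-body term. With $f(c)$ from Table~\ref{tab:three},
and $f=0$ in all other channels, we show that
\begin{equation}\label{eq:four}
 \la\Phi,F\Phi\ra\le\la\Phi,f(c)\varphi(n)\Phi\ra,
\end{equation}
where $c$ is the channel of spectator $3$ and $n$ is the degree in $d$. In
a sector $(S,L)$, $F$ is a matrix of size at most $2$ on the channels $3_+$
and $2_-$. Let $D$ be the diagonal matrix with entries
$D_+=f(3_+)\varphi(L-3)$ and $D_-=f(2_-)\varphi(L-2)$.

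Table~\ref{tab:four} lists $F$ and $D$ for $L\le12$, as obtained from
Eqs.~\eqref{eq:sums} and \eqref{eq:gen}. For example, at $(S,L)=(0,6)$ the
two orbital sums for $K$ are $276.6$ and $72.9$ in units of $10^{-5}$. This
gives $K=-276.6/8+72.9=38.3$, to which $A^\dagger A=191.7$ is added. The
table shows that $F\le D$ for $4\le L\le12$, except at $(S,L)=(2,4)$. For
$S=1$, one checks the diagonal entries and the determinant of $D-F$.

\begin{table}
\caption{The matrices $F$ and $D$ in units of $10^{-5}$, each entry correct
to within one unit. The $S=2$ and $S=0$ entries are to be compared with
$D_+$ and $D_-$, respectively.}
\label{tab:four}
\begin{ruledtabular}
\begin{tabular}{rrrrrrrr}
 & $S=2$ & $S=0$ & \multicolumn{3}{c}{$S=1$} & & \\
$L$ & $F$ & $F$ & $F_{++}$ & $F_{--}$ & $F_{+-}$ & $D_+$ & $D_-$\\ \hline
2 & & 2222 & & 2159 & & & 370\\
3 & 2726 & 1356 & $-629$ & 1949 & 2124 & 400 & 444\\
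4 & 3481 & $-304$ & $-854$ & $-186$ & 862 & 480 & 400\\
5 & 398 & 39 & $-49$ & $-55$ & $-209$ & 432 & 320\\
6 & $-246$ & 230 & 113 & 82 & 30 & 346 & 240\\
7 & 118 & $-35$ & 4 & $-4$ & 54 & 259 & 173\\
8 & 62 & 103 & $-3$ & 6 & $-20$ & 187 & 121\\
9 & $-18$ & $-5$ & 52 & 21 & 39 & 131 & 83\\
10 & 80 & 19 & $-3$ & $-1$ & $-2$ & 90 & 56\\
11 & $-4$ & 0 & 15 & 6 & 8 & 60 & 37\\
12 & 20 & 3 & 0 & 0 & 0 & 40 & 25
\end{tabular}
\end{ruledtabular}
\end{table}

For $L\ge13$, we write $\tilde M=\Lambda O\Lambda$, where
$\Lambda^2=\mathrm{diag}(\sqrt5/2,1/\sqrt5)$ and $O$ is orthogonal. The
degree of $Z_3$ in $\tilde b$ is $r+m$, and $\sqrt5/2<9/8$. Thus $K$ is
bounded by the diagonal matrix $5^{-n/2}G'$, where $G'$ is computed as $G$
with an extra factor $(9/8)^{r+m}$. Equation~\eqref{eq:sums} gives
$G'(3_+)<0.197$ and $G'(2_-)<0.174$, whence $K\le D/4$.

For $A$, we apply Cauchy's estimate on $|y|=1/3$. The absolute values of
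the two orbital sums add up to at most
\begin{equation*}
 \sqrt{\binom Lm2^{-m}3^{-L}}\,
 \Big[2+29\big(\tfrac32\big)^{m+1}\big(\tfrac35\big)^n\Big],
\end{equation*}
and the bracket is less than $3$. The squared spin factors are at most $1$
for $S=0,2$, and at most $25/48$ and $1/6$ for the two channels with $S=1$.
The resulting bound on $AD^{-1}A^\dagger$ is below $0.52$ at $L=13$ and
$14$, and decreases under $L\to L+2$. Hence $A^\dagger A\le3D/4$, and
$F\le D$ for all $L\ge13$.

In the remaining sectors, $L\le3$ and $(S,L)=(2,4)$, Table~\ref{tab:four}
gives $F-D\le0.032$. Here we use the Bose symmetry of $\Psi$. Let $\tau_c$
be the amplitude of $\Phi$ in the channel $c$ within the sector; it is a
vector in the other degrees of freedom. We claim that
\begin{equation}\label{eq:inner}
 |\tau_{3_+}|^2+|\tau_{2_-}|^2\le\tfrac54
 \big(|\tau_{0_+}|^2+|\tau_{1_-}|^2+|\tau_{2_+}|^2\big).
\end{equation}
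Since $f\varphi\ge0.04$ for the three channels on the right in these
sectors, Eq.~\eqref{eq:inner} completes the proof of Eq.~\eqref{eq:four}.

To verify the claim, let $\eta_1,\dots,\eta_4$ be the four coordinates
measured from their center of mass, and let $p_t$ be their power sums. At
$z_1=z_2$, up to a common factor,
\begin{equation*}
 \eta_1=\eta_2=-\sqrt2b-d,\quad\eta_3=2\sqrt2b-d,\quad\eta_4=3d .
\end{equation*}
For $S=2$ the orbital function is symmetric. At $L=3$ it is
$p_3\propto\sqrt2b^3-3b^2d+2d^3$, so that
$|\tau_{3_+}|^2=|\tau_{0_+}|^2/2$. At $L=4$ it is a combination of
$p_2^2\propto(b^2+d^2)^2$ and $p_4\propto6b^4-4\sqrt2b^3d+6b^2d^2+7d^4$.
Both obey $\tau_{3_+}=\frac{\sqrt3}2\tau_{2_+}-\frac1{\sqrt2}\tau_{0_+}$,
and the Cauchy-Schwarz inequality gives Eq.~\eqref{eq:inner}.

For $S=S_z=1$, the orbital function is a polynomial in the coordinate
$\eta$ of the $\da$ particle and in the $p_t$, modulo symmetric functions.
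At $L=2$ the only choice is $\eta^2$, which gives
$|\tau_{2_-}|=|\tau_{1_-}|$. At $L=3$ the combinations of $\eta^3$ and
$\eta p_2$ can be parametrized as
\begin{gather*}
 \tau_{2_-}=-6v,\qquad\tau_{3_+}=-2\sqrt3v,\\
 \tau_{1_-}=\tau_{2_+}=\sqrt2v',\qquad\tau_{0_+}=\sqrt6(v'+4v),
\end{gather*}
and $4|v'|^2+6|v'+4v|^2\ge\frac45\cdot48|v|^2$.

For $S=0$, particles $3$ and $4$ form a triplet, so the orbital function is
symmetric in them. It is divisible by
$(z_3-z_1)(z_4-z_1)\propto b(b+2\sqrt2d)$ because $0_-$ is absent. At $L=2$
this gives $|\tau_{2_-}|^2=|\tau_{1_-}|^2/4$. At $L=3$ the remaining factor
must be $\zeta$. This state is excluded, since $P_{34}\Phi$ vanishes for
odd $L+S$. Equation~\eqref{eq:inner} is thus proved.

\begin{table}
\caption{Functions of the channel for $m\le3$. The values of $f$ are exact
choices. The other entries are rounded.}
\label{tab:three}
\begin{ruledtabular}
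\begin{tabular}{crccccc}
$c$ & $w-h$ & $G$ & $f$ & $u$ & $B$ & $\epsilon$\\ \hline
$0_+$ & 1.87637 & 0 & 0.0625 & 0.0444 & 0.0453 & 1.2565\\
$1_-$ & 0.47760 & 0 & 0.04 & 0.0284 & 0.0386 & 0.1392\\
$2_+$ & 0.44797 & 0 & 0.04 & 0.0284 & 0.0556 & 0.1095\\
$2_-$ & $-0.11287$ & 0.09635 & 0.0037 & 0.0508 & 0.0556 & 0.0003\\
$3_+$ & $-0.09453$ & 0.08786 & 0.004 & 0.0468 & 0.0482 & 0.0032\\
$3_-$ & 0.00282 & 0 & 0 & 0 & 0.0482 & 0.0033
\end{tabular}
\end{ruledtabular}
\end{table}

% [ Completion on the plane ]

We now collect the estimates. We project spectator $i$ onto a channel and
apply Eq.~\eqref{eq:phi} with $q=3$ to the cluster $(1,2,i)$. Together with
Eq.~\eqref{eq:four}, this gives
\begin{equation}
 \sum_{i\ne j}\la\Phi,F_{ij}\Phi\ra\le\tfrac{25}3\la f\ra+0.71\,U[f].
\end{equation}
The five-body terms in Eq.~\eqref{eq:master} then add up to $U[u]$ with
$u=G/2+0.71f$. In Eq.~\eqref{eq:count} with $q=2$, we take $\beta_p=1/20$
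for $p=0,5,6,\dots,10$ and $\beta_p=0$ otherwise. The resulting $B$
satisfies $u\le B$ (Table~\ref{tab:three}). Applying Eq.~\eqref{eq:count}
to each $P_{ij}\Phi$, with spectators $i$ and $j$ omitted, and using
Eq.~\eqref{eq:V2}, we obtain
\begin{equation}
 U[u]\le\frac{7V+V_2}{20}\le\frac{9+E}{20}V+\frac{\la w^2\ra}{40}.
\end{equation}
The function
\begin{equation}
 \epsilon=w-h+\frac32G-\frac{25}3f-\frac{w^2}{40}+\frac{\varphi(m)}{1000}
\end{equation}
is nonnegative in every allowed channel. For $m\le3$ it is listed in
Table~\ref{tab:three}. For $m\ge4$ we use Eq.~\eqref{eq:tail} and
$w^2/40\le4^{-m}/10\le\varphi(m)/1000$. Finally, Eq.~\eqref{eq:phi} with
$q=2$ gives $\la\varphi\ra\le75/8+0.71V$. Equation~\eqref{eq:master} thus
implies
\begin{equation}
 0\le\frac{19}{21}+\frac3{320}+\la w\ra+\Big(0.951+\frac E{20}\Big)V .
\end{equation}
We may assume $E\le0.9$, so that the coefficient of $V$ is less than one.
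By Eq.~\eqref{eq:E},
\begin{equation}\label{eq:final}
 E\ge\frac2{21}-\frac3{320}>0.0858>\frac1{12},
\end{equation}
which proves Eq.~\eqref{eq:main} on the plane.

% [ Torus geometry ]

It remains to treat a torus, whose shorter side we denote by $R\ell$. We
regard a cluster of $q$ particles in a fixed internal state as one LLL
particle of charge $q$, and take $\Phi$ to be the normalized restriction of
$\Psi$ to $z_1=z_2$. We call a planar few-body kernel {\it local} if it
commutes with magnetic translations and, with the Gaussian factors
included, decays as a Gaussian in the diameter of the set of its arguments.
Examples are the restriction map, $P_{ij}$, the extraction of a channel,
and exponentially decaying functions of $m$ or of $(m,n)$. The map
$I_{r,a}$ is local with a prefactor $O((5/4)^r)$, so all sums over $r$
above converge to local kernels. We periodize a local kernel by summing
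over the lattice translations of its arguments, modulo common translations.
The periodization of $P_{ij}$ is exactly $4\pi\ell^2$ times the contact
interaction on the torus.

Periodization has two properties that we need. First, suppose that a local
operator has nonnegative expectation values in all planar states, or in all
restrictions of Bose-symmetric planar states. Then the same holds on the
torus. Indeed, we can lift a torus state to the plane, cut it off to a
large square, and project it onto the LLL. This preserves Bose symmetry,
and by locality the expectation value per cell converges to that on the
torus. In particular, Eq.~\eqref{eq:four} and the inequalities among
channel functions remain valid.

Second, when two local kernels are contracted over at least one particle,
periodization commutes with the contraction up to $O(e^{-\kappa R^2})$ in
operator norm, for some $\kappa>0$. The difference consists of terms in
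which two contracted particles receive different lattice translations. In
each such term, the arguments of one kernel have a diameter at least of
order $R$, and the Schur test gives the bound. For the same reason,
periodizing the coherent orbital and $\rho_\xi$ changes their norm bounds
by $O(e^{-\kappa R^2})$.

Every other step of the proof uses only permutations, the positivity of
symmetrizers, the Cauchy-Schwarz inequality, or
$\hat n\le1+\binom{\hat n}2$. These are exact on the torus. Since
$\|\Phi\|=1$ and each sum involves at most four spectators,
Eq.~\eqref{eq:final} holds with an error $O(N^4e^{-\kappa R^2})$.
Integrating $\hat n_\xi\le1+\binom{\hat n_\xi}2$ for all particles over the
torus shows that $N=O(R^2)$ whenever $E\le0.9$. The error therefore tends
to zero as $R\to\infty$, uniformly in $N$. The strict inequality in
Eq.~\eqref{eq:final} then gives Eq.~\eqref{eq:main} on all sufficiently
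large tori.

% [ Conclusion ]

In summary, we have proved that the contact Hamiltonian of a two-component
Bose gas in the LLL has a gap of at least $V_0/12$ above its zero-energy
states, independently of the particle numbers. At $\nu=1/3+1/3$, the
threefold ground state on a large torus is thus separated from all density
and spin excitations. The spike in the charge gap found in
Ref.~\cite{Furukawa12} persists in the thermodynamic limit, and no positive
value of $g_{\ua\da}/g$ closes either gap. We have not computed the torus
size beyond which the bound applies. The argument relies on the existence
of zero-energy states and does not cover the fillings $\nu=k/3+k/3$ with
$k\ge2$, where both the gap and the non-Abelian character of the ground
state remain open.

\begin{thebibliography}{99}
\bibitem{Cooper08} N. R. Cooper, Adv. Phys. {\bf 57}, 539 (2008).
\bibitem{Wilkin98} N. K. Wilkin, J. M. F. Gunn, and R. A. Smith,
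Phys. Rev. Lett. {\bf 80}, 2265 (1998).
\bibitem{Haldane83} F. D. M. Haldane, Phys. Rev. Lett. {\bf 51}, 605 (1983).
\bibitem{OpenAI26} OpenAI, {\it A Fock-space inequality and the Laughlin
spectral gap}, preprint (2026), github.com/openai/math.
\bibitem{Scheer26} M. G. Scheer and E. Khalaf, arXiv:2610.18854.
\bibitem{Gao26} Q. Gao, arXiv:2610.12700.
\bibitem{Seidel26} A. Seidel and X. Tang, arXiv:2612.41373. The scalar
counterparts of the absent channels, of Eq.~\eqref{eq:eigen}, and of
Eq.~\eqref{eq:count} are their Eqs.~(20), (23), and (28).
\bibitem{Comment_Shen} Reference~\cite{Seidel26} also describes a candidate
proof by Shen of the lower bound $1/3$ for scalar bosons, in units of the
pair energy.
\bibitem{Furukawa12} S. Furukawa and M. Ueda, Phys. Rev. A {\bf 86},
031604(R) (2012); arXiv:1205.2169.
\bibitem{Grass12} T. Gra{\ss}, B. Juli\'a-D\'{\i}az, N. Barber\'an, and
M. Lewenstein, Phys. Rev. A {\bf 86}, 021603(R) (2012); arXiv:1204.5423.
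\bibitem{Halperin83} B. I. Halperin, Helv. Phys. Acta {\bf 56}, 75 (1983).
\bibitem{Paredes02} B. Paredes, P. Zoller, and J. I. Cirac,
Phys. Rev. A {\bf 66}, 033609 (2002).
\bibitem{Ardonne99} E. Ardonne and K. Schoutens,
Phys. Rev. Lett. {\bf 82}, 5096 (1999).
\bibitem{Wu13} Y.-H. Wu and J. K. Jain, Phys. Rev. B {\bf 87}, 245123
(2013); arXiv:1304.7553.
\bibitem{Furukawa17} S. Furukawa and M. Ueda, Phys. Rev. A {\bf 96}, 053626
(2017); arXiv:1703.07222.
\bibitem{KeskiVakkuri93} E. Keski-Vakkuri and X.-G. Wen,
Int. J. Mod. Phys. B {\bf 7}, 4227 (1993).
\end{thebibliography}
\end{document}
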